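\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{The integral cohomology ring of the Hilbert scheme
of points on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\text{\bf Z}}
\def\Q{\text{\bf Q}}
\def\R{\text{\bf R}}
\def\C{\text{\bf C}}
\def\F{\text{\bf F}}
\def\P{\text{\bf P}}
\def\arrow{\rightarrow}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Map{\operatorname{Map}}
\def\dist{\operatorname{dist}}
\def\coker{\operatorname{coker}}
\def\Extcal{\mathcal{E}xt}
\def\homcal{\mathcal{H}om}
\def\I{\mathcal{I}}
\def\M{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\maketitle

For a compact complex surface $X$, write $X^{[n]}$ for the Hilbert
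scheme (or Douady space) of $n$ points on $X$. When $X$ is projective,
a basic theorem says that the ring $H^*(X^{[n]},\Q)$ depends only on
the ring $H^*(X,\Q)$ and the class $c_1(X)$. The proof involves
dividing by $n!$. So it does not tell us how torsion classes on
$X^{[n]}$ multiply, or how the Steenrod operations act. These could in
principle depend on the fundamental group of $X$, or even on its
smooth structure.

We prove the integral form of that theorem, for all compact complex
surfaces (Theorem \ref{main}). The ring $H^*(X^{[n]},\Z)$ is determined
by the rings $H^*(X,\Z/m)$ for $m\geq 0$, with their Bocksteins and
Pontryagin squares, the orientation, the class $c_1(X)$, and the complex
bordism class of the map $X\arrow BH_1(X,\Z)$. The last invariant can be
omitted when $H_1(X,\Z)$ has no 2-torsion, or is finite with Sylow
2-subgroup of the form $(\Z/2^r)^s$. The same data determine the mod $m$
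cohomology, the topological $K$-theory, and the complex cobordism of
$X^{[n]}$, together with all products, all cohomology operations, and
the Chern classes. For that conclusion, the hypotheses are necessary as
well as sufficient.

The main step is geometric. We show that a complex bordism between two
surfaces yields a bordism between their Hilbert schemes, over which the
$K$-theory class of the universal subscheme extends (Theorem
\ref{bordism}). As a result, all tautological integrals on $X^{[n]}$ are
bordism invariants, including those with finite coefficients.

Here is the earlier work that we know. The rational theorem is due to
Li, Qin, and Wang \cite{LQW}, building on Lehn \cite{Lehn}. Explicit
descriptions of the rational ring were given by Lehn and Sorger when
$K_X$ is numerically trivial \cite{LS}, and in general by
Costello--Grojnowski \cite{CG} and recently Li--Shi \cite{LiShi}.
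Ellingsrud, G\"ottsche, and Lehn proved the bordism invariance of Chern
numbers and of rational tautological integrals \cite{EGL}; see also
\cite{Rennemo}. Grivaux extended some of these results to Voisin's
Hilbert schemes of symplectic and almost complex 4-manifolds
\cite{Voisin, Grivaux}. Over the integers, Li and Qin found a basis
modulo torsion when $b_1(X)=0$ \cite{LQ}. For projective $X$ without
torsion in its cohomology, Markman (in the Poisson case) and Totaro (in
general) found generators for $H^*(X^{[n]},\Z)$ and showed that it has no
torsion \cite{Markman, Totaro}. Totaro also asked whether the groups
$H^*(X,\Z)$ always determine the groups $H^*(X^{[n]},\Z)$. We treat the
multiplicative counterpart of that question, in which both the
hypothesis and the conclusion are stronger.

The proof has three parts. First, the method of the diagonal
\cite{ES, Beauville, Markman, Totaro} presents the cohomology of
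$X^{[n]}$ as a quotient of that of a mapping space, with the relations
determined by one bordism class. Second, we show that this class depends
only on the bordism class of the surface. The difficulty is that a
bordism between complex surfaces is a real 5-manifold, which has no
Hilbert scheme. We get around that by cutting the surfaces into small
pieces along grids that avoid the $n$ points, and deforming the pieces
separately. Third, we recover the bordism class of the surface from its
cohomology.

Some questions are not settled here. We give no closed formula for the
integral cup product. We do not know whether the bordism class in
$BH_1(X,\Z)$ is needed if one only wants the ordinary cohomology ring of
$X^{[n]}$. Is there an analog for integral Chow rings? Is the stable
homotopy type of $X^{[n]}$ determined by the homotopy type of $X$ and
its fundamental class in $MU_4(X)$?

\section{Rational cohomology and Chern numbers}

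For comparison, we state the two theorems that will be refined. Neither
is used in the proofs. The first is \cite[Corollary 4.1]{LQW}, and the
second is \cite[Theorem 0.1]{EGL}.

\begin{theorem}
\label{rational}
Let $X$ and $X'$ be smooth complex projective surfaces. If there is a
ring isomorphism $H^*(X,\Q)\cong H^*(X',\Q)$ preserving the orientation
and $c_1$, then the rings $H^*(X^{[n]},\Q)$ and $H^*(X'^{[n]},\Q)$ are
isomorphic for all $n$.
\end{theorem}

\begin{theorem}
\label{egl}
For a smooth complex projective surface $X$, the class of $X^{[n]}$ in
the complex bordism group $MU_{4n}$ depends only on the class of $X$ in
$MU_4$.
\end{theorem}

Both proofs go by induction on $n$, using the nested Hilbert scheme
$X^{[n-1,n]}$. The map $X^{[n-1,n]}\arrow X^{[n]}$ has degree $n$, and
that is where torsion information is lost.

\section{The diagonal and tautological classes}

By a {\it complex-oriented theory} $R$, we mean a module spectrum over
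$MU$ in the stable homotopy category. Examples are ordinary cohomology
with any coefficients, topological $K$-theory $KU$, and $MU$ itself.

We use the following fact several times. Since the sheaf $C^{\infty}$ of
smooth complex-valued functions on a manifold is soft, a perfect complex
of $C^{\infty}$-modules is represented near any compact set by a bounded
complex of vector bundles, unique up to chain homotopy equivalence
\cite[Expos\'e II, section 2.3]{SGA6}. So a perfect complex that is exact
outside a compact set has a class in $K$-theory with compact support,
$K^0_c$. In particular, a coherent sheaf on a compact complex manifold
has a class in topological $K$-theory. Taking that class commutes with
pushforward by holomorphic maps, by the Riemann--Roch theorem
(\cite{BFM} for projective manifolds, \cite{AH, Levy} in general).

Let $X$ be a compact complex surface. Then $M=X^{[n]}$ is a compact
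complex manifold of dimension $2n$ \cite{dCM}. Let
$\pi\colon M\times M\times X\arrow M\times M$ be the projection. For
$i=1,2$, let $\cZ_i$ be the pullback of the universal subscheme from the
$i$th copy of $M$, with ideal sheaf $\I_i$, and let $Q_i$ be the class
of $O_{\cZ_i}$ in topological $K$-theory.

The $K$-theory class in the next lemma is that of Carlsson and Okounkov
\cite{CO}. For $X$ projective, Gholampour--Thomas's work implies that its
Chern class $c_{2n}$ is the class of the diagonal in the Chow ring
\cite{GT}, \cite[Corollary 2.2]{Totaro}. We need a statement that can be
used in cobordism.

\begin{lemma}
\label{diagonal}
There is a smooth complex vector bundle $E$ of rank $2n$ on $M\times M$
with
$$[E]=\pi_*\big( (1-Q_1^{\vee})Q_2+Q_1^{\vee}\big)\in K^0(M\times M),$$
and a smooth section of $E$ whose zero set is the diagonal $\Delta$ and
whose derivative is a complex-linear isomorphism from the normal bundle
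of $\Delta$ to $E|_{\Delta}$. Hence $[\Delta]=c_{2n}(E)$ in
$MU^{4n}(M\times M)$.
\end{lemma}

\begin{proof}
Let $C=R\homcal_{\pi}(\I_1,O_{\cZ_2})$. The ideal of a finite subscheme
of $X$ has projective dimension at most 1, and so $C$ is a perfect
complex of amplitude $[0,1]$. It has rank $n$. Represent
$C\otimes^L C^{\infty}$ by a map of smooth vector bundles
$d\colon V^0\arrow V^1$. The composite $\I_1\arrow O\arrow O_{\cZ_2}$
gives a section $s$ of $V^0$ with $d(s)=0$. At a point $(Z_1,Z_2)$, the
kernel of $d$ is $\Hom(I_{Z_1},O_{Z_2})$, and $s$ vanishes exactly when
$I_{Z_1}\subset I_{Z_2}$, that is, when $Z_1=Z_2$.

Next, $R\homcal_{\pi}(O_{\cZ_1},O)=G[-2]$ for a holomorphic vector bundle
$G$ of rank $n$. The natural map
$$G\arrow \Extcal^2_{\pi}(O_{\cZ_1},O_{\cZ_2})\cong \mathcal{H}^1(C)$$
is surjective, because $\Ext^3_X(O_{Z_1},I_{Z_2})=0$. So we have a
surjection of sheaves $G\otimes C^{\infty}\arrow\coker(d)$. By a
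partition of unity, it lifts to a map of smooth bundles $G\arrow V^1$.
Then $V^0\oplus G\arrow V^1$ is surjective. Let $E$ be its kernel. This
is a vector bundle of rank $2n$ with class $[C]+[G]$, which is the class
in the statement. The section $(s,0)$ of $E$ has zero set $\Delta$.

The derivative of $s$ at a point $(Z,Z)$ takes values in
$\ker(d)=\Hom(I_Z,O_Z)$. It does not depend on the choice of the complex
$V^0\arrow V^1$, and so it can be computed from a local holomorphic
representative of $C$. In particular, it is complex-linear. A tangent
vector $\varphi\in T_ZM=\Hom(I_Z,O_Z)$ corresponds to the ideal
$$\{f+\epsilon g: f\in I_Z,\ g\equiv\varphi(f) \bmod I_Z\}
\subset O_X[\epsilon]/(\epsilon^2),$$
which maps to $O_Z[\epsilon]/(\epsilon^2)$ by
$f+\epsilon g\mapsto\epsilon\varphi(f)$. So the derivative of $s$ takes
$(\varphi,0)$ to $\varphi$. It is therefore injective on the normal
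space to $\Delta$, and that space has the same dimension as the fiber of
$E$.
\end{proof}

For a space $Y$, define
$$\M(Y)=\Omega^{\infty}(KU\wedge Y_+).$$
This is a covariant homotopy functor of $Y$. By Poincar\'e duality in
$K$-theory, $\M(X)$ is equivalent to $\Map(X,\Z\times BU)$. So homotopy
classes of maps $B\arrow\M(X)$ are the elements of $K^0(B\times X)$. The
structure sheaf of the universal subscheme gives a map
$$u\colon X^{[n]}\arrow \M(X).$$
We call a class on $X^{[n]}$ {\it tautological} if it is pulled back by
$u$.

\begin{theorem}
\label{taut}
Let $X$ be a compact complex surface, and let
$z=u_*[X^{[n]}]\in MU_{4n}(\M(X))$. For every complex-oriented theory
$R$, the map $u_*$ is injective on $R$-homology, and $u^*$ induces an
isomorphism
$$R^*(X^{[n]})\cong R^*(\M(X))/\{a: a\cap z=0\}.$$
\end{theorem}

\begin{proof}
In the formula for $[E]$, replace $Q_1$ by the universal class in
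$K^0(\M(X)\times X)$. That gives an element of $K^0(\M(X)\times M)$. Let
$\kappa\in MU^{4n}(\M(X)\times M)$ be its Chern class $c_{2n}$. By Lemma
\ref{diagonal}, $(u\times 1)^*\kappa=[\Delta]$.

The slant product with $[\Delta]$, in either variable, is the Poincar\'e
duality isomorphism $D\colon R_*(M)\arrow R^{4n-*}(M)$, up to sign.
Using the second variable, we have $D(y)=\pm u^*(\kappa/y)$, and so $u^*$
is surjective. Using the first, $D(y)$ is up to sign the slant product
of $\kappa$ with $u_*y$, and so $u_*$ is injective. Finally,
$a\cap z=u_*(u^*a\cap[M])$, which is zero if and only if $u^*a=0$.
\end{proof}

If $H^*(X,\Z)$ is torsion-free, then $KU\wedge X_+$ is a free $KU$-module.
So each component of $\M(X)$ is a product of copies of $BU$ and $U$, and
it has torsion-free homology. Thus Theorem \ref{taut} contains
\cite[Theorem 3.1]{Totaro}. In general, the homology of $\M(X)$ has
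torsion, and so rational calculations are not enough to identify the
class $z$.

\section{Families of surfaces}

A {\it family of complex surfaces} over a smooth manifold $B$ (possibly
with boundary) is a submersion $S\arrow B$ with a complex structure on
each fiber, such that $S$ is locally diffeomorphic over $B$ to an open
subset of $B\times\C^2$, by a map that is holomorphic on fibers. The
fibers may be noncompact, disconnected, or empty. As in
\cite{Voisin}, the Hilbert schemes of the fibers form a smooth manifold
$S^{[n]}$ with a submersion to $B$, whose vertical tangent bundle is
complex. Indeed, a finite subset of a fiber is covered by disjoint
charts, and so $S^{[n]}$ is locally the product of $B$ with Hilbert
schemes of open subsets of $\C^2$. The transition maps are smooth by
Cauchy's integral formula. The same charts show that the Hilbert--Chow
map from $S^{[n]}$ to the fiberwise symmetric product of $S$ is proper.

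Suppose that $B$ is compact and that we are given a smooth section of
$S^{[n]}$, that is, a family $\cZ$ of subschemes of the fibers. Then
there is a class
$$[O_{\cZ}]\in K^0_c(S).$$
To define it, let $O$ be the sheaf of smooth functions on $S$ that are
holomorphic on fibers. Let $O_{\cZ}$ be its quotient by the functions
that vanish on each of the given subschemes. Near a point of the
support, use a chart of the form $B'\times D$, with $B'$ open in $B$ and
$D$ a small bidisc. The coordinate rings of the parts of the subschemes
in $D$ form a vector bundle $V$ on $B'$, on which the coordinates
$z_1,z_2$ act by commuting endomorphisms $\zeta_1,\zeta_2$. The Koszul
complex of $z_1-\zeta_1$ and $z_2-\zeta_2$ on $V\otimes O$ is a resolution
of $O_{\cZ}$. (Division by $z_i-\zeta_i$ with remainder is given by a
Cauchy integral, and so it preserves smooth dependence on parameters.)
So $O_{\cZ}\otimes^L_O C^{\infty}$ is a perfect complex with compact
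support, and $[O_{\cZ}]$ is its class. By the Koszul resolution, this
class commutes with base change and with open inclusions, and it is the
usual class when the family is holomorphic.

Two bordant surfaces need not be deformation equivalent. But they are
related in the following weaker way, in which a separate deformation is
allowed near each point of an ambient space.

\begin{definition}
\label{local}
Let $X$ and $X'$ be compact complex surfaces, smoothly embedded in an open
set $U\subset\R^N$. A {\it local deformation} from $X$ to $X'$ in $U$ is a
closed submanifold $S\subset [0,1]\times\R^N\times\R^N$ with the
structure of a family of complex surfaces over $[0,1]\times\R^N$, whose
fibers $S_{t,x}\subset\R^N$ satisfy:

(1) $S_{0,x}=X$ and $S_{1,x}=X'$ as complex surfaces, for all $x$;

(2) there are a number $\rho>0$ and a compact set $L\subset U$ such that,
for all $t$ and $x$, every point of $S_{t,x}$ at distance at most $\rho$
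from $x$ lies in $L$.
\end{definition}

Let $W$ be a complex bordism from $X$ to $X'$. Choose a large even number
$N\geq 6$, embed $W$ in $\R^N$, and let $U$ be an open regular
neighborhood of $W$. The next lemma is a form of the scanning
construction, as used for example in \cite{GMTW}.

\begin{lemma}
\label{scan}
There is a local deformation from $X$ to $X'$ in $U$.
\end{lemma}

\begin{proof}
Embed $W$ in $U\times[0,1]$ so that it agrees with $X\times[0,1]$ near
$t=0$ and with $X'\times[0,1]$ near $t=1$. Choose $\delta>0$ so small
that $X$, $X'$, and $W$ have tubular neighborhoods of radius $2\delta$.
Let $\eta\colon[0,\infty)\arrow[0,1]$ be a smooth function equal to 1
near 0 and to 0 on $[\delta,\infty)$. We build the deformation in
stages. In each formula, the surface is understood to be empty when the
denominator involving $\eta$ is zero.

In the first stage, write $\eta_x=\eta(\dist(x,X))$, and take the surfaces
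$$x+\frac{X-x}{1-t+t\eta_x},\qquad 0\leq t\leq 1.$$
They have the complex structure of $X$, and they equal $X$ at $t=0$.

For $p\in X$ and $0<s\leq 1$, let $X_{p,s}=(X-p)/s$, and let $X_{p,0}$ be
the tangent space $T_pX$. These form a closed submanifold of
$X\times[0,1]\times\R^N$, and a family of complex surfaces over
$X\times[0,1]$. Indeed, if $\phi$ is a local holomorphic parametrization
of $X$ and $p=\phi(z)$, then $w\mapsto(\phi(z+sw)-\phi(z))/s$ extends
smoothly to $s=0$ and gives a chart. In the second stage, for $x$ with
$\eta_x>0$, write $x=p+v$ with $p$ the nearest point of $X$, and take the
surfaces
$$x+\frac{X_{p,s}-v}{\eta_x},$$
with $s$ going from 1 to 0. This starts where the first stage ended.
Since $p$ is also the nearest point of $X$ to $p+sv$, the distance from
$x$ to this surface is $|v|/\eta_x$.

For the third stage, let $\nu$ be the normal bundle of $W$ in
$\R^N\times[0,1]$. For some $k$, the bundle $TW\oplus\R^{2k-1}$ has a
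complex structure that restricts to $TX\oplus\C^k$ and $TX'\oplus\C^k$
on the boundary. The Stiefel manifold $U(k+2)/U(2)$ is 4-connected and
$W$ has dimension 5. So the complex $k$-frame on the boundary extends
over $W$. Its complement is a complex bundle $\theta$ of rank 2 on $W$
that extends $TX$ and $TX'$. We have an isomorphism
$\theta\oplus\nu\oplus\R^{2k}\cong\R^{N+2k}$ which is the obvious one on
the boundary. Since $O(N+2k)/O(N)$ is 5-connected, it is homotopic
relative to the boundary to the stabilization of an isomorphism of real
bundles
$$g\colon\theta\oplus\nu\arrow W\times\R^N.$$
On the boundary, $g$ is the decomposition of $\R^N$ into tangent and
normal spaces. For $(x,t)$ in the tubular neighborhood of $W$, write
$(x,t)=w+v$ with $w\in W$ and $v\in\nu_w$, and take the affine plane
$$x+g(\theta_w)-\frac{g(v)}{\eta(|v|)},$$
with the complex structure of $\theta_w$. Outside the tubular
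neighborhood, take the empty surface. At $t=0$, this agrees with the end
of the second stage. Finish by running the first two stages backwards
for $X'$. Reparametrize time so that the stages fit together smoothly.

In each stage, the distance from $x$ to the surface tends to infinity as
the denominator tends to zero. So the total space is closed. Also, there
is a constant $c>0$ such that the distance from $x$ to the surface is
always at least $c$ times the distance from $x$ to the image of $W$ under
the projection $U\times[0,1]\arrow U$. That gives property (2), for small
$\rho$.
\end{proof}

\section{Bordism invariance}

\begin{theorem}
\label{bordism}
Let $X$ and $X'$ be compact complex surfaces, with continuous maps to a
space $Y$ that have the same class in $MU_4(Y)$. Then, for every
$n\geq 0$, the maps
$$X^{[n]}\arrow\M(X)\arrow\M(Y)\quad\text{and}\quad
X'^{[n]}\arrow\M(X')\arrow\M(Y)$$
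have the same class in $MU_{4n}(\M(Y))$.
\end{theorem}

When $Y$ is a point, this gives a proof of Theorem \ref{egl} that
constructs the bordism directly. One idea in the proof comes from Voisin
\cite{Voisin}: we form a relative Hilbert scheme over an auxiliary
parameter space, and then require the parameter to be a given function of
the support of the subscheme.

\begin{proof}
We can assume that $n\geq 1$. Let $W\arrow Y$ be a bordism between the two
maps, and choose $U\subset\R^N=\C^{N/2}$ as in the previous section.
Since $U$ retracts onto $W$, it suffices to treat the case $Y=U$. Let $S$
be a local deformation from $X$ to $X'$ in $U$ (Lemma \ref{scan}), with
$\rho$ and $L$ as in Definition \ref{local}.

We first choose the grids. Let $\ell=nN$, and let $\epsilon>0$ be so small
that a cube of side $\epsilon$ in $\R^N$ has diameter at most $\rho$. For
$0\leq j\leq\ell$, let $\Pi_j\subset\R^N$ be the set of points with at
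least one coordinate in $\epsilon(\Z+j/(\ell+1))$. The complement of
$\Pi_j$ is a disjoint union of open cubes. For $y\notin\Pi_j$, let
$\gamma_j(y)$ be the center of the cube containing $y$. Any $n$ points
have only $\ell$ coordinates in all, and so there is at least one $\Pi_j$
that contains none of them.

Next, we interpolate between the grids. Let $\Lambda$ be the affine space
of all $\lambda\in\R^{\ell+1}$ with $\sum\lambda_j=1$, with distances
measured by the maximum norm. Choose smooth functions
$w_j\colon\Lambda\arrow[0,1]$ with sum 1 such that $w_j(\lambda)=0$ when
$\lambda_j\leq 0$. On the open set
$$\Omega=\{(\lambda,y)\in\Lambda\times\R^N:
y\notin\Pi_j\text{ for every $j$ with }\lambda_j\geq 0\},$$
define $\gamma(\lambda,y)=\sum_j w_j(\lambda)\gamma_j(y)$. Near any point
of $\Omega$, this is a smooth function of $\lambda$ alone. Also,
$|\gamma(\lambda,y)-y|\leq\rho$. Let
$$\cS=\{(t,\lambda,y)\in[0,1]\times\Omega:
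y\in S_{t,\gamma(\lambda,y)}\}.$$
Locally, $\cS$ is the pullback of $S$ by a smooth map from
$[0,1]\times\Lambda$ to $[0,1]\times\R^N$. So $\cS$ is a closed
submanifold of $[0,1]\times\Omega$, and it is a family of complex
surfaces over $[0,1]\times\Lambda$. All its fibers are contained in $L$.
The fiber over $(0,\lambda)$ is $X-\bigcup_{\lambda_j\geq 0}\Pi_j$, and
likewise for $t=1$ and $X'$. Thus the relative Hilbert scheme $\cS^{[n]}$
is a manifold of dimension $4n+\ell+1$, and its boundary is an open
subset of $\Lambda\times(X^{[n]}\amalg X'^{[n]})$.

We now cut out a compact submanifold of $\cS^{[n]}$. For a 0-cycle
$\xi=y_1+\cdots+y_n$ in $\R^N$, let $d_j(\xi)=\min_i\dist(y_i,\Pi_j)$.
These numbers are not all zero. So the formula
$$\sigma_j(\xi)=\frac{(\ell+2)\,d_j(\xi)}{d_0(\xi)+\cdots+d_{\ell}(\xi)}-1$$
defines a continuous map $\sigma$ from the symmetric product $S^n\R^N$ to
$\Lambda$. Here $\sigma_j(\xi)=-1$ whenever $\xi$ meets $\Pi_j$. It follows
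that
\begin{equation}
\label{avoid}
|\lambda-\sigma(\xi)|\leq 1/2\quad\text{implies}\quad
(\lambda,y_i)\in\Omega\text{ for all }i.
\end{equation}
For a subscheme $Z$, write $\sigma(Z)$ for the value of $\sigma$ on the
associated 0-cycle. Define a continuous map
$$F\colon\cS^{[n]}\arrow\R^{\ell},\qquad
F(t,\lambda,Z)=\lambda-\sigma(Z),$$
where $\R^{\ell}$ is the vector space of translations of $\Lambda$.

We claim that the set where $|F|\leq 1/2$ is compact. The set of points
$(t,\lambda,y_1,\ldots,y_n)$ in $[0,1]\times\Lambda\times L^n$ with
$|\lambda-\sigma(y_1+\cdots+y_n)|\leq 1/2$ is compact. On that set, the
conditions $(t,\lambda,y_i)\in\cS$ are closed, by (\ref{avoid}) and the
fact that $\cS$ is closed in $[0,1]\times\Omega$. So the inequality
defines a compact subset of the fiberwise symmetric product of $\cS$.
The claim follows, because the Hilbert--Chow map is proper.

Choose a smooth map
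$\widetilde{\sigma}\colon X^{[n]}\amalg X'^{[n]}\arrow\Lambda$ within
$1/8$ of $\sigma$. By (\ref{avoid}), its whole graph is contained in the
boundary of $\cS^{[n]}$. The map $\lambda-\widetilde{\sigma}(Z)$ is a
submersion on that boundary. So we can extend it to a smooth map
$\widetilde{F}\colon\cS^{[n]}\arrow\R^{\ell}$ that is within $1/4$ of $F$
and has 0 as a regular value. Then $\widetilde{W}=\widetilde{F}^{-1}(0)$
is a compact manifold of dimension $4n+1$. Its boundary is the graph of
$\widetilde{\sigma}$, which we identify with $X^{[n]}\amalg X'^{[n]}$. The
normal bundle of $\widetilde{W}$ and the tangent bundle of
$[0,1]\times\Lambda$ are trivialized. So the vertical tangent bundle of
$\cS^{[n]}$ gives a stable complex structure on $\widetilde{W}$. On the
boundary, the derivative of $\widetilde{F}$ along $\Lambda$ is the
identity, and so this structure restricts to the usual ones at the two
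ends. Thus $\widetilde{W}$ is a complex bordism from $X^{[n]}$ to
$X'^{[n]}$.

It remains to map $\widetilde{W}$ to $\M(U)$. By Poincar\'e duality for
the open subset $U$ of $\C^{N/2}$, homotopy classes of maps from a
compact manifold $B$ to $\M(U)$ are the elements of $K^0_c(B\times U)$. In
these terms, composition with $\M(X)\arrow\M(U)$ is the Gysin
homomorphism $K^0(B\times X)\arrow K^0_c(B\times U)$. Let
$\widetilde{\cS}\arrow\widetilde{W}$ be the pullback of the family $\cS$.
It carries a tautological family of subschemes, and hence a class
$[O_{\cZ}]\in K^0_c(\widetilde{\cS})$. Moreover, $\widetilde{\cS}$ is a
locally closed submanifold of $\widetilde{W}\times U$. Its normal bundle
is stably complex, being the difference of $\C^{N/2}$ and the vertical
tangent bundle. So the Gysin image of $[O_{\cZ}]$ is an element of
$K^0_c(\widetilde{W}\times U)$, that is, a map
$\widetilde{W}\arrow\M(U)$. Over the boundary component $X^{[n]}$, the
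family $\widetilde{\cS}$ is an open neighborhood of the universal
subscheme in $X^{[n]}\times X$. So our map restricts to the composite
$X^{[n]}\arrow\M(X)\arrow\M(U)$. The same holds for $X'$.
\end{proof}

\section{The bordism class of a surface}

From now on, surfaces are connected. We write $\Z/0$ for $\Z$. For $m>0$,
let $\beta\colon H^i(X,\Z/m)\arrow H^{i+1}(X,\Z)$ be the Bockstein. For $q$
a power of 2, we also have the Pontryagin square
$H^2(X,\Z/q)\arrow H^4(X,\Z/2q)$. These are the operations that Whitehead
used to classify simply connected 4-dimensional complexes
\cite{Whitehead}.

A {\it marking} of a compact complex surface $X$ is a finite list of
classes $a_i\in H^{d_i}(X,\Z/q_i)$, with $d_i>0$ and with each $q_i$ zero
or a prime power, such that evaluation on these classes gives an
isomorphism
$$H_d(X,\Z)\cong\bigoplus_{d_i=d}\Z/q_i$$
for every $d>0$. Markings exist, by the universal coefficient theorem.
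We view a marking as a map
$$f\colon X\arrow Y=\prod_i K(\Z/q_i,d_i).$$
Let $A=\pi_1Y\cong H_1(X,\Z)$, so that $BA$ is a factor of $Y$. The next
two lemmas describe the class of $f$ in $MU_4(Y)$.

\begin{lemma}
\label{detect}
For $k\leq 4$, an element of $H_k(Y,\Z)$ is determined by its values on the
cohomology classes obtained from the fundamental classes of the factors by
Bocksteins, Pontryagin squares, reduction of coefficients, and products.
\end{lemma}

\begin{proof}
Let $K=K(\Z/q,d)$ be one factor, with fundamental class $\iota$. The
nonzero groups $H_j(K,\Z)$ with $0<j\leq 4$ are as follows \cite{EM}. Each
is cyclic, and the class listed maps it isomorphically to the coefficient
group.
$$\begin{array}{lll}
j=d & \Z/q & \iota\\
j=3,\ d=1,\ q\neq 0 & \Z/q & \iota\cdot\beta\iota\\
j=4,\ d=2,\ q\text{ odd or zero}\quad & \Z/q & \iota^2\\
j=4,\ d=2,\ q=2^r & \Z/2q\quad & \text{the Pontryagin square of }\iota
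\end{array}$$
These classes give a map in the derived category from the chain complex of
$K$ to a sum of shifted cyclic groups, which is an isomorphism on homology
in degrees at most 4. By the K\"unneth formula, the tensor product of these
maps over all the factors of $Y$ has the same property.

The target is a sum of shifts of complexes
$\Z/m_1\otimes^L\cdots\otimes^L\Z/m_r$. The homology of such a complex is
killed by $m=\gcd(m_1,\ldots,m_r)$, and so it injects into the homology
with coefficients $\Z/m$. Modulo $m$, the standard free resolution of each
$\Z/m_i$ has zero differential. Its dual has a basis given by the
reductions of the fundamental class and (if $m_i\neq 0$) its Bockstein. So
the homology modulo $m$ is detected by products of those classes.
\end{proof}

\begin{lemma}
\label{class}
Let $f\colon X\arrow Y$ and $f'\colon X'\arrow Y$ be markings of two compact
complex surfaces with the same Chern numbers. Suppose that
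$$f_*[X]=f'_*[X']\quad\text{and}\quad
f_*(c_1(X)\cap[X])=f'_*(c_1(X')\cap[X'])$$
in $H_*(Y,\Z)$. Suppose also that one of the following holds: $X$ and $X'$
have the same class in $MU_4(BA)$; or $A$ has no 2-torsion; or $A$ is
finite with Sylow 2-subgroup $(\Z/2^r)^s$. Then $f$ and $f'$ have the same
class in $MU_4(Y)$.
\end{lemma}

\begin{proof}
The difference of the two classes maps to zero in $MU_4$ and in
$H_4(Y,\Z)$. By the Atiyah--Hirzebruch spectral sequence, it has the form
$[\P^1]y$, for some $y$ in $\widetilde{MU}_2(Y)=H_2(Y,\Z)$. The
homomorphism $MU_4(Y)\arrow H_2(Y,\Z)$ given by capping with $c_1$ takes
$[\P^1]y$ to $2y$. So $2y=0$. Write $y=y_1+y_2$ according to the
decomposition
$$H_2(Y,\Z)=H_2(BA,\Z)\oplus\pi_2Y=\Lambda^2A\oplus\pi_2Y.$$

Let $q$ be a power of 2. The circle bundle $B\Z/q\arrow\C\P^{\infty}$ has
Euler class $qx-\binom{q}{2}[\P^1]x^2+\cdots$ in $MU^2(\C\P^{\infty})$. So
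the Gysin sequence gives classes $e_1\in MU_1(B\Z/q)$ and
$e_3\in MU_3(B\Z/q)$, with $e_1$ a generator, such that $qe_1=0$ and
$qe_3=\binom{q}{2}[\P^1]e_1=(q/2)[\P^1]e_1$. Therefore
$$[\P^1]\cdot(q/2)(e_1\times e_1)=qe_3\times e_1=e_3\times qe_1=0$$
in $MU_4(B\Z/q\times B\Z/q)$. That is, $[\P^1]$ kills the element of order
2 in $H_2(B\Z/q\times B\Z/q,\Z)=\Z/q$. The cup product map
$B\Z/q\times B\Z/q\arrow K(\Z/q,2)$ is an isomorphism on $H_2$, and so the
same holds for $K(\Z/q,2)$. It follows that $[\P^1]y_2=0$.

The remaining term $[\P^1]y_1$ is the difference of the classes of $X$ and
$X'$ in the summand $MU_4(BA)$. If $A$ has no 2-torsion, then $y_1=0$. If
$A$ is finite with Sylow 2-subgroup $(\Z/q)^s$, then $y_1$ is a sum of
elements of order 2 that come from subgroups $(\Z/q)^2$, and so
$[\P^1]y_1=0$ by the same calculation.
\end{proof}

\section{The integral cohomology ring}

\begin{definition}
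\label{equivalent}
Two compact complex manifolds $M$ and $M'$ of the same dimension are
{\it cohomologically equivalent} if there are isomorphisms of graded groups
$R^*(M)\cong R^*(M')$, for all complex-oriented theories $R$, that commute
with pushforward to a point, match the Chern classes of the tangent
bundles in $MU^*$, and commute with every operation
$$R_1^{i_1}(-)\times\cdots\times R_k^{i_k}(-)\arrow R^i(-)$$
that is natural for maps of CW complexes.
\end{definition}

The operations need not be additive or stable. Thus cohomologically
equivalent manifolds have isomorphic integral cohomology rings, isomorphic
mod $p$ cohomology as algebras over the Steenrod algebra, isomorphic
$\lambda$-rings $K^0$, and isomorphic complex cobordism rings.

\begin{theorem}
\label{main}
Let $X$ and $X'$ be compact connected complex surfaces, and let
$A=H_1(X,\Z)$. The following are equivalent.
\begin{enumerate}
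\item[(1)] (a) There are isomorphisms of graded rings
$H^*(X,\Z/m)\cong H^*(X',\Z/m)$ for all $m\geq 0$ that commute with
coefficient homomorphisms, Bocksteins, and Pontryagin squares, and preserve
the orientation class and $c_1$; and

(b) the natural map $X\arrow BA$ and the map $X'\arrow BA$ that corresponds
to it under these isomorphisms have the same class in $MU_4(BA)$.
\item[(2)] There are markings $X\arrow Y$ and $X'\arrow Y$ with the same
class in $MU_4(Y)$.
\item[(3)] The Hilbert schemes $X^{[n]}$ and $X'^{[n]}$ are cohomologically
equivalent for every $n\geq 0$.
\item[(4)] The surfaces $X$ and $X'$ are cohomologically equivalent.
\end{enumerate}
Condition (1)(b) follows from (1)(a) if $A$ has no 2-torsion, or if $A$ is
finite with Sylow 2-subgroup of the form $(\Z/2^r)^s$.
\end{theorem}

\begin{proof}
Assume (1)(a), and choose a marking $(a_i)$ of $X$. Any list of classes
defines a map in the derived category from the reduced chain complex to
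$\bigoplus\Z/q_i[d_i]$, and we can test whether that is an isomorphism on
mod $p$ cohomology. Namely, the list is a marking if and only if, for every
prime $p$, the reductions of the classes $a_i$ with $p\mid q_i$ and of the
classes $\beta a_i$ with $p\mid q_i\neq 0$ form a basis for the reduced
cohomology with coefficients $\F_p$. So the corresponding classes on $X'$
are a marking too. The two surfaces have the same $c_1^2$ and the same
Euler characteristic. By Lemma \ref{detect}, the two equalities in
$H_*(Y,\Z)$ required by Lemma \ref{class} hold. That lemma shows that (1)
implies (2), and it also proves the last sentence of the theorem.

Now assume (2), and let $W\arrow Y$ be a complex bordism between the
markings $f$ and $f'$. By surgery on 0-spheres and circles in the interior
of the 5-manifold $W$, we can assume that $W$ is connected and that
$\pi_1W\arrow\pi_1Y=A$ is an isomorphism \cite[section 3]{Kreck}. Then
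$H_1(X',\Z)\arrow H_1(W,\Z)$ is an isomorphism. By Poincar\'e--Lefschetz
duality, for every abelian group $G$,
\begin{equation}
\label{vanish}
H^i(W,X;G)\cong H_{5-i}(W,X';G)=0\quad\text{for }i\geq 4.
\end{equation}

We use this to identify $\M(X)$ with $\M(X')$. Let $ku$ be connective
$K$-theory. Choose a base point in $X$, and let $P=ku\wedge X$, a
$ku$-module with $\pi_iP=0$ for $i\leq 0$. Multiplication by the Bott class
gives a cofiber sequence
$$\Sigma^2P\arrow P\arrow H\Z\wedge X.$$
The marking gives an equivalence of $H\Z$-modules from $H\Z\wedge X$ to
$\bigvee_i\Sigma^{d_i}H\Z/q_i$. So we have a principal fibration
$\Omega^{\infty}P\arrow Y$ with 2-connected fiber, and the unit map
$X\arrow\Omega^{\infty}P$ is a lift of $f$. The obstructions to extending it
to a lift of $W\arrow Y$ lie in the groups (\ref{vanish}). So there is such
a lift $W\arrow\Omega^{\infty}P$. Together with the map from $W$ to a point,
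it gives a map of $ku$-modules
$$r\colon ku\wedge W_+\arrow ku\vee P.$$
The restrictions of $r$ to $ku\wedge X_+$ and to $ku\wedge X'_+$ become
equivalences modulo the Bott class, because $f$ and $f'$ are markings. So
the Bott class acts invertibly on the cofiber of either restriction. These
cofibers are bounded below, and hence they are zero.

Invert the Bott class, and let $\M=\Omega^{\infty}(KU\vee(KU\wedge X))$. We
obtain a map $\M(W)\arrow\M$ whose composites with $\M(X)\arrow\M(W)$ and
$\M(X')\arrow\M(W)$ are both equivalences. Let $M=X^{[n]}$ and
$M'=X'^{[n]}$, and write $u\colon M\arrow\M$ and $u'\colon M'\arrow\M$ for
the resulting maps. By Theorem \ref{bordism}, applied to the inclusions of
$X$ and $X'$ into $W$, the maps $u$ and $u'$ have the same class $z$ in
$MU_{4n}(\M)$.

By Theorem \ref{taut}, $u^*$ and $u'^*$ are surjective with the same
kernel, for every complex-oriented theory $R$. That defines isomorphisms
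$R^*(M)\cong R^*(M')$. They commute with all natural operations, because
$u^*$ and $u'^*$ do. They commute with pushforward to a point, because the
pushforward of $u^*a$ or $u'^*a$ is $\langle a,z\rangle$. For the Chern
classes, choose $a\in MU^{2i}(\M)$ with $u^*a=c_i(M)$. The Chern classes
extend over a bordism from $u$ to $u'$, and so
$$u'_*(c_i(M')\cap[M'])=u_*(c_i(M)\cap[M])=a\cap z=u'_*(u'^*a\cap[M']).$$
Since $u'_*$ is injective, $u'^*a=c_i(M')$. This proves (3).

Taking $n=1$ shows that (3) implies (4). Finally, assume (4). Then (1)(a)
is immediate. For (1)(b), use the complex-oriented theory
$R^i(B)=\Hom(MU_i(B),\Q/\Z)$. A homomorphism
$\chi\colon MU_4(BA)\arrow\Q/\Z$ is an element of $R^4(BA)$, and hence a
natural operation $H^1(-,A)\arrow R^4(-)$. Applying it to a map
$X\arrow BA$ and pushing forward to a point gives the value of $\chi$ on
the bordism class of that map. So the two classes in (1)(b) have the same
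image under every $\chi$, and they are equal.
\end{proof}

\begin{example}
The theorem applies to surfaces with torsion that are far from being
homotopy equivalent. Let $X$ and $X'$ be obtained from a rational elliptic
surface by logarithmic transformations of multiplicities $(3,27)$ and
$(3,3,5)$, respectively; see \cite[Chapters I and II]{FM} for the topology
of such surfaces. Then $\pi_1X=\Z/3$, while $\pi_1X'$ is the infinite
triangle group of type $(3,3,5)$. In both cases $H_1=\Z/3$, and $H^2$
modulo torsion is a unimodular lattice of signature $(1,9)$. The canonical
class is numerically $17/27$ or $17/15$ times a general fiber. So in both
cases it is 17 times a primitive isotropic characteristic vector, and such
a vector is unique up to isometry. We can therefore choose bases
$x_1,\ldots,x_{10}$ for complements to the torsion in $H^2(X,\Z)$ and
$H^2(X',\Z)$, with the same intersection matrix and with $c_1=-17x_1$.

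On each surface, let $a$ be a generator of $H^1$ with coefficients $\F_3$.
The orthogonal complement of the $x_i$ in $H^2$ with coefficients $\F_3$ is
a nondegenerate plane that contains the nonzero isotropic vector $\beta a$.
So it contains a class $b$ with $b^2=0$ and $\int b\,\beta a=1$. The classes
$a,b,x_1,\ldots,x_{10}$ and the orientation class form a marking. We have
$a^2=0$ and $\int a\,\beta b=\int b\,\beta a$, and so all the numbers in
Lemma \ref{detect} agree for the two surfaces. By Lemma \ref{class},
condition (2) of the theorem holds. So $X^{[n]}$ and $X'^{[n]}$ have
isomorphic integral cohomology rings, and isomorphic mod 3 cohomology as
algebras over the Steenrod algebra, for every $n$.
\end{example}

\end{document}
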